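\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\swapnumbers
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Orbits of holomorphic flows]
{Orbits of holomorphic flows in the complement of compact sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No complete holomorphic vector field on a Stein manifold of dimension
$n\ge2$ has all its orbits dense. On $\C^n$ a complete field either has a
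globally attracting zero or has orbits that avoid any given compact set.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{LR} Loray and Rebelo constructed polynomial vector fields on $\C^n$,
$n\ge2$, all of whose nonconstant orbits are dense. One may ask whether a
\emph{complete} holomorphic vector field, that is, one whose flow $\phi_t$ is
defined for all $t\in\C$, can behave in this way. This is the complex-time
form of Ulam's problem on minimal dynamics in Euclidean space
\cite[Problem 115]{SB}; see \cite{LY} for homeomorphisms of the plane. What we
know of earlier work on it comes from classification theorems in dimension
two, which assume that the flow is proper or algebraic \cite{Su}, or that the
field or its foliation is polynomial \cite{Br,Bu}. We answer the question in
every dimension, with no condition on the field. Here $\Haus^s$ denotes
$s$-dimensional Hausdorff measure for any Riemannian metric.

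\begin{theorem}\label{main}
Let $V$ be a complete holomorphic vector field on a connected Stein manifold
$X$ of dimension $n\ge2$. Then the points whose orbit is not dense in $X$ form
a set of positive $\Haus^{2n-1}$-measure.
\end{theorem}

The reason is that, with three exceptions, there are many orbits which stay
outside any given compact set. For an open set $U\subset X$ let $E(U)$ be the
union of the orbits that do not meet $U$. This is a closed set. Convergence of
maps will always mean locally uniform convergence.

\begin{theorem}\label{structure}
Let $V$ and $X$ be as in Theorem \ref{main}, and suppose that
$\Haus^{2n-1}(E(U))=0$ for some nonempty open set $U\subset\subset X$. Then one
of the following holds:
\begin{itemize}
\item[(A)] $V$ has a zero $p$, and there is a $T\in\C$ such that
$\phi_{jT}\to p$ on $X$ as $j\to+\infty$;
\item[(B)] $V$ has a closed orbit $Z\cong\C/T\Z$, $T\neq0$, such that
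$\phi_{jT}$ converges to a holomorphic retraction of $X$ onto $Z$ as
$j\to+\infty$;
\item[(C)] $n=2$, and the flow makes $X$ a holomorphic principal $\C$-bundle
over a compact Riemann surface of positive genus.
\end{itemize}
In particular, if $X=\C^n$ and {\rm (A)} fails, then the orbits that avoid any
given compact set fill a set of positive $\Haus^{2n-1}$-measure.
\end{theorem}

In each of the three cases some compact set meets every orbit, so this
classifies the cocompact holomorphic flows on Stein manifolds. The exponent
$2n-1$ in Theorem \ref{structure} is best possible (Theorem \ref{sharp}). The
Stein hypothesis cannot be dropped, as linear flows on complex tori show. All
three cases occur:

\begin{example}
Let $V=z\,\partial_z+iw\,\partial_w$, so that
$\phi_t(z,w)=(e^tz,e^{it}w)$. On $\C^2$ we are in case (A), with $T=-1+i$. On
$\C^*\times\C$ we are in case (B), with $Z=\{w=0\}$ and $T=2\pi i$. On
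$\C^*\times\C^*$ we are in case (C): the orbits are the fibres of the map
$\log w-i\log z$ onto the torus $\C/2\pi(\Z+i\Z)$.
\end{example}

Earlier structure theorems for flows on Stein manifolds start from extra data,
such as a singularity of a given type \cite{ISY} or an invariant transverse
foliation \cite{Sc}. We produce such a foliation from the distribution of the
orbits alone. By a theorem of Hartogs, the time that an orbit needs to leave a
large compact set gives rise to a plurisubharmonic function. We renormalize
these functions in the way one forms Busemann functions in geometry. A positive
combination of the limits turns out to be constant, which forces them to be
pluriharmonic.

\section{Construction}

In this section $X$ is a connected Stein manifold of dimension $n\geq1$ with a
smooth strictly plurisubharmonic exhaustion function $\rho$, and $\phi$ is a
holomorphic action of $\C^k$ on $X$. Theorems \ref{main} and \ref{structure}
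concern $k=1$; general $k$ will be used in Section \ref{remarks}. We write psh
for plurisubharmonic, and
$\langle t,\theta\rangle=\Re\sum t_l\overline\theta_l$.

\begin{definition}
Let $\theta\in\C^k$. A \emph{$\theta$-clock} is a psh function
$c\not\equiv-\infty$ on $X$ such that
$$
c(\phi_t(x))=c(x)+\langle t,\theta\rangle
\quad\text{for all } t\in\C^k,\ x\in X.
$$
\end{definition}

We recall two classical facts; see \cite[\S2.6]{H1} and
\cite[Theorem 3.2.12]{H2}. In both, $Y$ is a connected complex manifold.

\begin{itemize}
\item[(H)] (Hartogs) Let $D$ be $\C^k$ or the unit disk, let $\sigma$ be a
continuous psh function on $Y\times D$, and let $a\in\R$. If $\sigma(y,0)<a$,
let $r(y)$ be the radius of the largest ball about $0$ in $D$ on which
$\sigma(y,\cdot)<a$. Then $-\log r$ is psh (the value $-\infty$ is allowed).

\item[(K)] Let $u_j$ be psh functions on open subsets of $Y$. Suppose that on
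each compact set they are defined and uniformly bounded above for large $j$,
and that $\max_{K_0}u_j\ge0$ for some compact set $K_0$ and all large $j$. Then
a subsequence converges almost everywhere to a psh function
$u\not\equiv-\infty$ on $Y$.
\end{itemize}

We also use that two psh functions which agree almost everywhere are equal.
Our first lemma is a standard way of getting around a thin set.

\begin{lemma}\label{hull}
Let $E$ be a closed subset of an $n$-dimensional complex manifold $Y$, with
$\Haus^{2n-1}(E)=0$. For every compact $K\subset Y$ there are compact sets
$L\supset K$ and $C\subset L\setminus E$ such that $\sup_Kv\le\sup_Cv$ for
every function $v$ that is psh near $L$.
\end{lemma}

\begin{proof}
Work in a chart centered at a point $x\in K$. Apply Eilenberg's inequality
\cite[2.10.25]{Fe} to the projection from the punctured chart to
$\mathbb P^{n-1}$. It shows that some complex line through $x$ meets $E$ in a
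set of length zero. Hence a small circle about $x$ in this line misses $E$, and
so do all its sufficiently small translates. The disks that these circles bound
cover a neighborhood of $x$. Cover $K$ by finitely many such neighborhoods and
use the maximum principle on the disks.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{first}
Suppose that $\Haus^{2n-1}(E(U))=0$ for some nonempty open set
$U\subset\subset X$. Then:
\begin{itemize}
\item[(i)] every invariant psh function on $X$ is constant;
\item[(ii)] either there are a fixed point $p$ of the action and a $T\in\C^k$
with $\phi_{jT}\to p$ on $X$, or there is a pluriharmonic $\theta$-clock for
some unit vector $\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
The open sets $U_N=\bigcup_{|s|\le N}\phi_s(U)$ exhaust $X\setminus E(U)$. By
Lemma \ref{hull}, for every compact $K\subset X$ there is an $N=N(K)$ such that
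\begin{equation}\label{max}
\sup_Kv\le\sup_{U_N}v\quad\text{for all psh functions $v$ on $X$.}
\end{equation}
An invariant psh function therefore attains its global maximum on
$\overline U$, and (i) follows.

For $a\in\R$ and $x\in X$ define the closed sets
$$
F_a(x)=\{t\in\C^k:\rho(\phi_t(x))\ge a\},\qquad
F_a=\bigcup_{x\in\overline U}F_a(x).
$$
Then $F_a(\phi_s(x))=F_a(x)-s$. If $\dist(t,F_a)>N$, the maximum of
$\rho\circ\phi_t$ on $\overline{U_N}$ is less than $a$. So \eqref{max} gives
\begin{equation}\label{near}
F_a(x)\subset\{t:\dist(t,F_a)\le N(K)\}\quad\text{for all } x\in K
\text{ and all } a.
\end{equation}
Put $R_a=\sup_t\dist(t,F_a)$. Since $R_a\ge\dist(0,F_a)$, we have
$R_a\to\infty$ as $a\to\infty$.

\smallskip
\emph{Suppose first that $R_a=\infty$ for some $a$.} Choose $t_j$ with
$\dist(t_j,F_a)\to\infty$. By \eqref{near}, $\phi_{t_j}$ maps any given compact
set into $\{\rho<a\}$ when $j$ is large. As $X$ embeds in a Euclidean space,
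Montel's theorem lets us assume that $\phi_{t_j}$ converges to a holomorphic
map $\psi:X\to\{\rho\le a\}$. For each $x$ the entire map
$s\mapsto\phi_s(\psi(x))=\psi(\phi_s(x))$ is bounded, hence constant. So $\psi$
takes values in the fixed point set of the action, and it is the identity on
that set. The fixed point set is thus a compact connected analytic subset of
$X$, that is, a single point $p$.

Now $\phi_{t_j}\to p$, so $p$ is an attracting fixed point of $\phi_T$ for
$T=t_{j_0}$ with $j_0$ large. Its basin is invariant under the action, and it
contains $\phi_{t_j}(x)$ for any $x$ once $j$ is large. The basin is therefore
all of $X$, and the first alternative in (ii) holds.

\smallskip
\emph{Suppose now that $R_a<\infty$ for all $a$.} Consider all sequences
$(a_j,t_j,e_j)$ such that $e_j$ is a point of $F_{a_j}$ nearest to $t_j$ and
$r_j=|e_j-t_j|\to\infty$. Let $\Theta$ be the set of all limits of the
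corresponding unit vectors $\theta_j=(e_j-t_j)/r_j$. A diagonal argument shows
that $\Theta$ is closed.

\smallskip
\emph{Claim 1. The convex hull of $\Theta$ contains $0$.}
Let $u$ be a unit vector. Take $a_j=j$, choose $t_j'$ with
$\dist(t_j',F_j)\ge R_j-1/j$, and put $t_j=t_j'+u$. Let $e_j$ be a point of
$F_j$ nearest to $t_j$. Then $R_j-2\le r_j\le R_j$, so $r_j\to\infty$, and
$$
r_j-1/j\le|e_j-t_j'|=|r_j\theta_j+u|=r_j+\langle u,\theta_j\rangle+o(1).
$$
Thus some $\theta\in\Theta$ has $\langle u,\theta\rangle\ge0$. Since $u$ was
arbitrary, no hyperplane strictly separates $0$ from the compact set $\Theta$.

\smallskip
\emph{Claim 2. For every $\theta\in\Theta$ there is a $\theta$-clock.}
Take a sequence as above with $\theta_j\to\theta$. Let $m_j=(t_j+e_j)/2$, and
put
$$
d_j(x)=\dist(m_j,F_{a_j}(x)),\qquad
u_j=-\frac{r_j}{2}\log\frac{2d_j}{r_j}.
$$
By (H) the function $u_j$ is psh on the open set $\{d_j>0\}$. For $x$ in a
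compact set $K$, \eqref{near} shows that
\begin{equation}\label{ball}
|f-t_j|\ge r_j-N(K)\quad\text{for all } f\in F_{a_j}(x).
\end{equation}
Hence $d_j\ge r_j/2-N(K)$ and $u_j\le N(K)+o(1)$ on $K$. On the other hand
$e_j\in F_{a_j}(x_j)$ for some $x_j\in\overline U$, and then $u_j(x_j)\ge0$. By
(K) we may assume that $u_j$ converges almost everywhere to a psh function
$c\not\equiv-\infty$. Consequently
\begin{equation}\label{asym}
d_j(x)=r_j/2-c(x)+o(1)\quad\text{for almost every } x.
\end{equation}

Fix $s\in\C^k$. For almost every $x$, \eqref{asym} holds at both $x$ and
$\phi_s(x)$, with finite values of $c$. For such an $x$ let $f_j$ be a point of
$F_{a_j}(x)$ nearest to $m_j$, and put $v_j=2(f_j-m_j)/r_j$. Then $|v_j|\to1$
by \eqref{asym}, and $|v_j+\theta_j|=2|f_j-t_j|/r_j\ge2-o(1)$ by \eqref{ball}.
The parallelogram law gives $v_j\to\theta$. Since
$f_j-s\in F_{a_j}(\phi_s(x))$, we get
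$$
d_j(\phi_s(x))\le|f_j-m_j-s|=d_j(x)-\langle s,\theta\rangle+o(1).
$$
So $c\circ\phi_s\ge c+\langle s,\theta\rangle$ almost everywhere. The same
inequality for $-s$ gives equality almost everywhere, hence everywhere. This
proves Claim 2.

\smallskip
By the two claims there are unit vectors $\theta^1,\dots,\theta^m$ with clocks
$c_1,\dots,c_m$, and numbers $\alpha_l>0$ with $\sum\alpha_l\theta^l=0$. The
psh function $\sum\alpha_lc_l$ is invariant and not identically $-\infty$. By
(i) it is a finite constant. The positive currents $\alpha_l\,dd^cc_l$ have sum
zero, so they all vanish, and $c_1$ is pluriharmonic.
\end{proof}

When $k=1$ we may multiply the vector field by $\theta$ and so assume that
$\theta=1$. The clock then measures real time. We now look for a second clock
that measures imaginary time, and for this we replace balls by half-strips.

\begin{lemma}\label{second}
Let $k=1$, let $U$ be as in Lemma \ref{first}, and suppose that there is a
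pluriharmonic $1$-clock $c$. Then either there is a pluriharmonic $i$-clock, or
{\rm (B)} holds.
\end{lemma}

\begin{proof}
Lift the flow to the universal covering $\pi:\widetilde X\to X$. We have
$c\circ\pi=\Re\tau$ with $\tau$ holomorphic, and $\tau\circ\phi_t=\tau+t$. The
flow therefore identifies $\widetilde X$ with $\C\times\Sigma$, where
$\Sigma=\{\tau=0\}$ is a connected complex manifold. A deck transformation
$\gamma$ commutes with the flow and preserves $\Re\tau$, so it has the form
$$
(t,y)\mapsto(t+i\omega(\gamma),\gamma y),\qquad\omega(\gamma)\in\R .
$$
Choose an open set $W\subset\subset\Sigma$ with $U\subset\pi(\C\times W)$. The
sets $\C\times\gamma W$ cover the complement of $\pi^{-1}(E(U))$. Apply Lemma
\ref{hull} on $\widetilde X$ to functions that do not depend on $t$. For each
compact $K\subset\Sigma$ we get a compact $K'\subset\Sigma$ and a finite set
$\Gamma_K$ of deck transformations such that
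\begin{equation}\label{max2}
\sup_Kv\le\max_{\gamma\in\Gamma_K}\ \sup_{y\in W}v(\gamma y)
\quad\text{for all $v$ psh near $K'$.}
\end{equation}
Put $N(K)=\max_{\gamma\in\Gamma_K}|\omega(\gamma)|$.

\smallskip
\emph{Step 1. If $\rho(\pi(is,y))$ is unbounded for $s>0$, $y\in\overline W$,
then there is an $i$-clock.}

For $\epsilon>0$ let $G$ be the positive Green function, with pole at $i$, of
the half-strip
$$
S=\{t\in\C:|\Re t|<\pi/(2\epsilon),\ \Im t>0\}.
$$
The function $\xi=e^{i\epsilon t}$ maps $S$ onto the half-disk
$\{|\xi|<1,\ \Re\xi>0\}$. By reflection and the Hopf lemma, near $\xi=0$ we have
$G=h(\xi)\Re\xi$ with $h$ continuous and $h(0)>0$. So for each real $\omega$,
\begin{equation}\label{green}
G(t+i\omega)/G(t)\to e^{-\epsilon\omega}\quad\text{as } \Im t\to+\infty,
\text{ uniformly in } \Re t.
\end{equation}
Write $F_a(y)=\{t:\rho(\pi(t,y))\ge a\}$, so that
$F_a(\gamma y)=F_a(y)+i\omega(\gamma)$. Define
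$$
q_a(y)=\sup\{G(t):t\in S\cap F_a(y)\},
$$
with $q_a(y)=0$ if this set is empty. Map $S$ conformally onto the unit disk,
sending $i$ to $0$. Then (H) says that $q_a$ is psh on
$\{y:i\notin F_a(y)\}$, and this open set contains any given compact set when
$a$ is large. By hypothesis $\max_{\overline W}q_a>0$ for all $\epsilon$ and
$a$.

Fix $\epsilon$ and $\gamma$, and let $y$ range over a compact set. As
$a\to\infty$, the imaginary parts of all points of $S\cap F_a(y)$ and of
$S\cap F_a(\gamma y)$ tend uniformly to $+\infty$. For large $a$, translation
by $i\omega(\gamma)$ therefore maps the first set onto the second. Hence
\eqref{green} gives
$q_a(\gamma y)=(1+o(1))e^{-\epsilon\omega(\gamma)}q_a(y)$, uniformly in $y$.

Now exhaust $\Sigma$ by compact sets $K_j\supset\overline W$, and enumerate the
deck transformations. For $\epsilon=1/j$ choose $a$ so large that the function
$w_j=q_a/\max_{\overline W}q_a$ is psh near $K_j$ and satisfies
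\begin{equation}\label{eigen}
|w_j(\gamma y)-e^{-\omega(\gamma)/j}w_j(y)|\le j^{-2}w_j(y)
\end{equation}
for $y\in K_j$ and the first $j$ transformations $\gamma$. Put $b_j=j(w_j-1)$.
Then $\max_{\overline W}b_j=0$, and by \eqref{max2} and \eqref{eigen} we have
$b_j\le N(K)+o(1)$ on each compact set $K$. By (K) a subsequence of $b_j$
converges almost everywhere to a psh function $b\not\equiv-\infty$. Along this
subsequence $w_j\to1$ almost everywhere, so \eqref{eigen} yields
$b(\gamma y)=b(y)-\omega(\gamma)$. The psh function $b(y)+\Im t$ is thus
invariant under all deck transformations, and it descends to an $i$-clock on
$X$.

\smallskip
\emph{Step 2. If $\rho(\pi(is,y))\le a$ for all $s>0$, $y\in\overline W$, then
{\rm (B)} holds.}

Apply \eqref{max2} to $v(y)=\rho(\pi(is,y))$, using that
$\pi(is,\gamma y)=\pi(is-i\omega(\gamma),y)$. We find that
$\rho(\pi(is,y))\le a$ for $y\in K$ and $s>N(K)$. Since
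$$
\phi_{is}(\pi(t,y))=\phi_{\Re t}\bigl(\pi(i(s+\Im t),y)\bigr),
$$
the family $\{\phi_{is}\}_{s\ge0}$ is locally uniformly bounded, hence normal.
Moreover every limit map for $s\to+\infty$ commutes with the flow, preserves
$c$, and sends $M=\{c=0\}$ into $\{\rho\le a\}$.

Choose $s_j>0$ with $s_{j+1}\ge3s_j$ such that $\phi_{is_j}$ converges to a map
$\chi$. Along a subsequence, $\phi_{i(s_{j+1}-s_j)}\to\psi$ and
$\phi_{i(s_{j+1}-2s_j)}\to\chi'$. Then $\psi\circ\chi=\chi$ and
$\chi\circ\chi'=\psi$, whence $\psi\circ\psi=\psi$. The image $Z$ of the
holomorphic retraction $\psi$ is a closed connected complex submanifold
\cite{Ca}. It is invariant under the flow, and $Z\cap M=\psi(M)$ is compact and
nonempty.

Locally $c$ is the real part of a holomorphic function that has derivative $1$
along the flow. So $Z\cap M$ is foliated by complex manifolds of dimension
$\dim Z-1$. The strictly psh function $\rho$ attains a maximum on $Z\cap M$,
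and therefore $\dim Z=1$. The flow has no fixed point, so $Z$ is a single
orbit. Its periods are imaginary because $c$ is a $1$-clock, and $Z\cap M$ is
compact. Hence $Z\cong\C/T\Z$ with $T\in i\R$ and $\Im T>0$.

Write $i(s_{j+1}-s_j)=l_jT+i\sigma_j$ with $l_j\in\Z$ and $|\sigma_j|\le|T|/2$.
As $\psi$ is the identity on $Z$, along our subsequence we have
$\sigma_j\to0$, and so $\phi_{l_jT}\to\psi$. The maps $\phi_{lT}$, $l\ge0$, are
equicontinuous on compact sets and fix $Z$ pointwise. Writing
$\phi_{lT}=\phi_{(l-l_j)T}\circ\phi_{l_jT}$, we see that the whole sequence
$\phi_{lT}$ converges to $\psi$. This is (B).

\smallskip
Both steps also apply to the reversed flow $\phi_{-t}$ with the clock $-c$. So
if (B) fails, there are an $i$-clock and a $(-i)$-clock. Their sum is
invariant, hence constant by Lemma \ref{first}(i), and so both are
pluriharmonic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
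Assume that (A) and (B) fail. After multiplying $V$ by a constant, Lemmas
\ref{first} and \ref{second} give a pluriharmonic $1$-clock $c$ and a
pluriharmonic $i$-clock $c'$. The smooth function $\kappa=c+ic'$ satisfies
$\kappa\circ\phi_t=\kappa+t$. The action is therefore free and proper, and $X$
is a holomorphic principal $\C$-bundle over a connected complex manifold $Q$ of
dimension $n-1$.

The image of $U$ in $Q$ is relatively compact, and it is dense because $E(U)$
has no interior. So $Q$ is compact. As $X$ is homotopy equivalent to $Q$, we
have $H_{2n-2}(X,\Z)\neq0$. A Stein manifold of dimension $n$ has no homology
above degree $n$ \cite{AF}, and hence $n=2$. If $Q$ had genus zero, the bundle
would be trivial since $H^1(\mathbb P^1,\mathcal O)=0$, and $X$ would contain a
compact curve. Thus (C) holds.

In cases (B) and (C) we have $H^1(X,\R)\ne0$, which gives the last assertion of
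the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the points with nondense orbit form a set of
$\Haus^{2n-1}$-measure zero. This set contains $E(U)$ for every nonempty open
$U$, so Theorem \ref{structure} applies. In case (C) every orbit is closed, a
contradiction.

Consider case (B), and let $\psi$ be the retraction, which commutes with the
flow. Suppose that $x,x'\notin Z$ and $\phi_{t_j}(x)\to x'$. Then
$\phi_{t_j}(\psi(x))\to\psi(x')$ in $Z$, so $t_j=l_jT+\sigma_j$ with $l_j\in\Z$
and $\sigma_j$ bounded. A subsequence with $l_j\to+\infty$ would give
$x'\in Z$, and one with $l_j\to-\infty$ would give $x\in Z$. So $t_j$ is
bounded and $x'$ lies on the orbit of $x$. Thus the closure of every orbit lies
in the union of that orbit with $Z$, and again no orbit is dense.

In case (A) we remove an invariant hypersurface, using Koenigs' construction.
Take coordinates centered at $p$, and let $\mu<1$ be the spectral radius of
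$d\phi_T(p)$. Choose a linear form $\ell\ne0$ and $\lambda\in\C$ with
$\ell\circ dV(p)=\lambda\ell$ and $|e^{\lambda T}|=\mu$. For each $t$ we have
$\ell(\phi_t(x))=e^{\lambda t}\ell(x)+O(|x|^2)$ near $p$. If
$\mu<\nu<\sqrt\mu$, then $|\phi_{jT}(x)|=O(\nu^j)$, locally uniformly on $X$.
It follows that the limit
$$
f=\lim_{j\to\infty}e^{-j\lambda T}\,\ell\circ\phi_{jT}
$$
exists and is holomorphic on $X$, with $f(p)=0$, $df(p)=\ell$ and
$f\circ\phi_t=e^{\lambda t}f$. So $X'=\{f\neq0\}$ is a connected invariant Stein
manifold. It contains no zero of $V$, since $p$ is the only one. Our assumption
holds on $X'$ as well, and there only (B) and (C) are possible. Both have just
been excluded.
\end{proof}

\section{Concluding remarks}\label{remarks}

A holomorphic vector field on $\C^n$ that is complete in real time is complete
in complex time \cite{F1}. So Theorem \ref{main} also excludes real
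one-parameter groups of automorphisms of $\C^n$ with all orbits dense. For
actions of higher rank, Lemma \ref{first} gives a characterization of $\C^n$.

\begin{theorem}\label{rank}
Let $\C^k$ act holomorphically on a connected Stein manifold $X$ of dimension
$n$ with $H^1(X,\R)=0$. If some compact set meets every orbit, then $X$ is
biholomorphic to $\C^n$ and the action has a closed orbit. In particular, if
all orbits are dense, then the action is transitive.
\end{theorem}

\begin{proof}
We use induction on $k$. If $k=0$ then $X$ is compact, hence a point, and the
case $n=0$ is trivial. Otherwise apply Lemma \ref{first} with $U$ a
neighborhood of the compact set. In the first alternative the fixed point is a
closed orbit, and $X$ is the basin of an attracting fixed point of an
automorphism. Such a basin is biholomorphic to $\C^n$; the proof in
\cite[Appendix]{RR} applies on any complex manifold.

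In the second alternative the $\theta$-clock is the real part of a holomorphic
function $\tau$, and $\tau\circ\phi_t=\tau+\sum t_l\overline\theta_l$. Then
$(s,y)\mapsto\phi_{s\theta}(y)$ is a biholomorphism from $\C\times\Sigma$ onto
$X$, where $\Sigma=\{\tau=0\}$. So $\Sigma$ is connected and Stein, with
$H^1(\Sigma,\R)=0$. The complex hyperplane $\theta^\perp\cong\C^{k-1}$ acts on
$\Sigma$, and the projection of the given compact set meets all its orbits. By
induction $\Sigma\cong\C^{n-1}$ and $\Sigma$ contains a closed orbit $O$. Then
$\C\times O$ is a closed orbit in $X$.
\end{proof}

For $k\ge2$ the condition on $H^1$ is needed even for the last statement. The
subgroup $\{(e^s,e^t,e^{is+\beta t}):s,t\in\C\}$ of $(\C^*)^3$ is dense when
$\beta=\sqrt2+i\sqrt3$, because $\Z+i\Z+\beta\Z$ is then dense in $\C$.

Finally we show that the exponent in Theorem \ref{structure} cannot be raised.
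Let $\B$ be the open unit ball of $\C^n$.

\begin{theorem}\label{sharp}
For every $n\ge2$ there is a complete holomorphic vector field without zeros on
$\C^n$ for which $E(\B)$ has Hausdorff dimension $2n-1$.
\end{theorem}

\begin{proof}
We use approximation by conjugation \cite{AK}, in the Baire category form of
\cite{FH}. Write points of $\C^n$ as $(z,w)$ with $w=(w_1,\dots,w_{n-1})$. Call
a flow \emph{straight} if an automorphism of $\C^n$ conjugates it to the flow
of $\partial_z$. Let $\mathcal T$ be the closure of the set of straight flows
in $\mathcal O(\C\times\C^n,\C^n)$. It is a complete metric space, and its
elements are holomorphic flows.

Let $\mathcal G_m\subset\mathcal T$ consist of the flows whose generator has no
zero in $m\overline\B$, and for which $E(\B)\cap m\overline\B$ is covered by
finitely many open balls whose radii $r_l$ satisfy
$\sum r_l^{2n-1+1/m}<1/m$. The part of $m\overline\B$ outside these balls is
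compact, and each of its points is carried into $\B$ by the flow at some time.
This persists under small perturbations, so $\mathcal G_m$ is open. A flow in
$\bigcap_m\mathcal G_m$ has no fixed point and satisfies $\dim E(\B)\le2n-1$,
with equality by Theorem \ref{structure}. By Baire's theorem it remains to
approximate a given straight flow by flows in $\mathcal G_m$.

Choose coordinates in which this flow is generated by $\partial_z$. In these
coordinates $\B$ becomes an open set $U$, which we may assume contains $0$, and
$m\overline\B$ lies in a closed polydisk $K$ of radius $R$ about $0$. For a
small $\eta>0$ we cut a channel out of the disk of radius $R$, putting
$$
A=\{\zeta:|\zeta|\le R,\ \dist(\zeta,[0,\infty))\ge2\eta\},\qquad
D=\{\zeta:|\zeta|\le\eta\}.
$$
We may assume that $\{0\}\times D^{n-1}\subset U$. The compact sets $A$ and $D$
are disjoint, and their union has connected complement. A holomorphic function
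without critical points near such a union is a uniform limit on it of entire
functions without critical points \cite[Theorem 2.1]{F2}. So there is an entire
function $p$, with $p'$ nowhere zero, such that
$$
|p(\zeta)-\zeta|<1\ \text{ on } A,\qquad
|p(\zeta)-(R+3)\zeta/\eta|<1\ \text{ on } D.
$$
For $N>0$ define an automorphism of the $(z,w_1)$-plane by
$$
(z,w_1)\mapsto\bigl(N\zeta,\ p(\zeta)-p'(\zeta)z/N\bigr),\qquad
\zeta=w_1+z/N .
$$
As $N\to\infty$ its second component tends to $p(w_1)$. A direct computation
shows that it pulls $\partial_z$ back to
$$
\Bigl(1-\frac{z\,p''(\zeta)}{N\,p'(\zeta)}\Bigr)\partial_z
+\frac{z\,p''(\zeta)}{N^2p'(\zeta)}\,\partial_{w_1},
$$
which tends to $\partial_z$. Apply such maps successively in the planes
$(z,w_1),\dots,(z,w_{n-1})$, choosing each $N$ sufficiently large in turn. The
composition is an automorphism $\Psi=(\Psi_0,P)$ of $\C^n$, with
$P:\C^n\to\C^{n-1}$, such that:
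\begin{itemize}
\item[(1)] the straight flow of $\Psi^*\partial_z$ is as close to the given
flow as we like;
\item[(2)] on $K$ the $j$-th component of $P$ differs from $p(w_j)$ by less
than $1/4$.
\end{itemize}
The orbits of the new flow are the fibres of $P$. By (2) and Rouch\'e's
theorem, $P(\{0\}\times D^{n-1})$ contains the polydisk of radius $R+3/2$. Also
by (2), $P$ maps $K\cap(\C\times A^{n-1})$ into this polydisk. Hence every point
of $K\cap E(U)$ satisfies $|\Im w_j|<2\eta$ for some $j$. It follows that
$K\cap E(U)$ is covered by $O(\eta^{1-2n})$ balls of radius $\eta$. The change
back to the original coordinates is Lipschitz near $K$ and does not depend on
$\eta$. So the new flow lies in $\mathcal G_m$ if $\eta$ is small enough.
\end{proof}

Commutativity of the group is used in an essential way in \eqref{near}. We do
not know whether Theorem \ref{rank} remains true for nilpotent complex Lie
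groups.

\begin{thebibliography}{99}

\bibitem{AF} A. Andreotti and T. Frankel, \emph{The Lefschetz theorem on
hyperplane sections}, Ann. of Math. (2) \textbf{69} (1959), 713--717.

\bibitem{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic
theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970),
1--35.

\bibitem{Br} M. Brunella, \emph{Complete polynomial vector fields on the
complex plane}, Topology \textbf{43} (2004), 433--445.

\bibitem{Bu} A. Bustinduy, \emph{Complete holomorphic vector fields on $\C^2$
whose underlying foliation is polynomial}, Internat. J. Math. \textbf{21}
(2010), 333--347.

\bibitem{Ca} H. Cartan, \emph{Sur les r\'etractions d'une vari\'et\'e}, C. R.
Acad. Sci. Paris S\'er. I Math. \textbf{303} (1986), 715.

\bibitem{FH} A. Fathi and M. R. Herman, \emph{Existence de diff\'eomorphismes
minimaux}, Ast\'erisque \textbf{49} (1977), 37--59.

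\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{F1} F. Forstneri\v c, \emph{Actions of $(\R,+)$ and $(\C,+)$ on complex
manifolds}, Math. Z. \textbf{223} (1996), 123--153.

\bibitem{F2} F. Forstneri\v c, \emph{Noncritical holomorphic functions on Stein
manifolds}, Acta Math. \textbf{191} (2003), 143--189.

\bibitem{H1} L. H\"ormander, \emph{An introduction to complex analysis in
several variables}, 3rd ed., North-Holland, 1990.

\bibitem{H2} L. H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.

\bibitem{ISY} T. Ito, B. Sc\'ardua and Y. Yamagishi, \emph{On holomorphic flows
on Stein surfaces: transversality, dicriticalness and stability},
arXiv:1407.4553.

\bibitem{LY} P. Le Calvez and J.-C. Yoccoz, \emph{Un th\'eor\`eme d'indice pour
les hom\'eomorphismes du plan au voisinage d'un point fixe}, Ann. of Math. (2)
\textbf{146} (1997), 241--293.

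\bibitem{LR} F. Loray and J. C. Rebelo, \emph{Minimal, rigid foliations by
curves on $\C\mathbb P^n$}, J. Eur. Math. Soc. \textbf{5} (2003), 147--201.

\bibitem{SB} R. D. Mauldin (ed.), \emph{The Scottish Book}, Birkh\"auser, 1981.

\bibitem{RR} J.-P. Rosay and W. Rudin, \emph{Holomorphic maps from $\C^n$ to
$\C^n$}, Trans. Amer. Math. Soc. \textbf{310} (1988), 47--86.

\bibitem{Sc} B. Sc\'ardua, \emph{Holomorphic Tischler fibration theorem for
Stein spaces}, arXiv:2610.34383.

\bibitem{Su} M. Suzuki, \emph{Sur les op\'erations holomorphes du groupe additif
complexe sur l'espace de deux variables complexes}, Ann. Sci. \'Ecole Norm. Sup.
(4) \textbf{10} (1977), 517--546.

\end{thebibliography}

\end{document}
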